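\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
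\newcommand{\fa}{\widehat{\mathfrak a}}
\newcommand{\fb}{\widehat{\mathfrak b}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\one}{\mathbf 1}
\newcommand{\pH}{{}^p\!H}
\numberwithin{equation}{section}

\begin{document}

\title{Clozel's conjecture on Arthur types via central sheaves in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H\subset G$ be split connected reductive groups over the ring of integers of a non-archimedean local field $F$. Clozel conjectured that if an unramified representation of Arthur type is restricted from $G(F)$ to $H(F)$, or induced from $H(F)$ to $G(F)$, then the unramified spectrum of the result has a single Arthur $SL_2$-type, which depends only on the type one started with. We prove this for all such pairs and all types, and we give a formula for the new type. We use nearby cycles on a Grassmannian with two legs to turn one identity on the local Hecke stack into a relation that holds on all vectors. The identity comes from the hard Lefschetz theorem and Lusztig's two-sided cells. As an application, we determine the unramified Arthur type of tensor products and of $L^2(G(F)/H(F))$.
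\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Arthur's conjectures attach to an automorphic representation a homomorphism from $SL_2$ to the dual group, the same at every place. By the principle of Burger and Sarnak \cite{BS}, restriction and induction preserve the automorphic spectrum. Clozel \cite{Clo} observed that these two statements have a purely local consequence: restriction and induction should act on the set of Arthur $SL_2$'s. The goal of this paper is to prove this consequence unconditionally.

Let $F$ be a non-archimedean local field with ring of integers $O$ and residue field $\mathbb F_q$. Let $H\subset G$ be a closed immersion of split connected reductive group schemes over $O$. We treat two cases together:
\[
\text{(R)}\quad (A,B)=(G,H),\qquad\qquad \text{(I)}\quad (A,B)=(H,G).
\]
For a unitary representation $\pi$ of $A(F)$, put
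\[
\Pi=\big(\Ind_{A(F)}^{G(F)}\pi\big)\big|_{B(F)}.
\]
Thus $\Pi$ is the restriction of $\pi$ in case (R), and its unitary induction in case (I).

For a nilpotent element $e$ in the Lie algebra of a dual group, let $h_e$ be the dominant cocharacter attached to it by the Jacobson--Morozov theorem. It determines the orbit of $e$.

\begin{definition}
An irreducible representation of $A(F)$ with a nonzero $A(O)$-fixed vector is \emph{unramified of Arthur type $e$} if its Satake parameter is conjugate to
\[
z\cdot\phi\begin{pmatrix}q^{1/2}&\\&q^{-1/2}\end{pmatrix},
\]
where $\phi:SL_2\to\widehat A$ corresponds to $e$ and $z$ lies in a compact subgroup of the centralizer of $\phi$.
\end{definition}

These representations are unitary by the work of Barbasch and Moy \cite{BM}. The tempered ones are those of type $0$.

Choose split maximal tori $T_H\subset T_G$, with cocharacter lattices $\Lambda_H\subset\Lambda_G$, and a rational Weyl-invariant inner product on $\Lambda_G$. For $\mu\in\Lambda_H\otimes\mathbb R$, let $\mu^A$ and $\mu^B$ be its dominant conjugates for $A$ and for $B$. Put
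\[
d_G(\mu)=\sum_{\alpha>0}|\langle\alpha,\mu\rangle|,
\]
the sum being over the positive roots of $G$, and define $d_H(\mu)$ in the same way. Set
\begin{equation}\label{eq:b}
\kappa(\mu)=d_G(\mu)-d_H(\mu),\qquad b(\mu)=\langle h_e,\mu^A\rangle-\kappa(\mu).
\end{equation}

\begin{theorem}[See Subsection \ref{ss:end}]\label{thm:main}
For every nilpotent orbit $e$ of $\widehat A$ there is a nilpotent orbit $e'$ of $\widehat B$ with the following properties.
\begin{enumerate}
\item If $\pi$ is unramified of Arthur type $e$, then every unramified representation of $B(F)$ weakly contained in $\Pi$ is of Arthur type $e'$.
\item If $\mu_0\in\Lambda_H\otimes\mathbb R$ maximizes $b(\mu)-\frac12|\mu|^2$, then $h_{e'}=(\mu_0^B,\,\cdot\,)$.
\end{enumerate}
\end{theorem}

Part (1) is Clozel's conjecture for the pair $H\subset G$. Part (2) shows that $e'$ depends only on $e$ and on the root data, and not on $F$. It is not clear beforehand that the vector in (2) comes from a nilpotent orbit.

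Restricting to the diagonal gives the following consequence.

\begin{corollary}\label{cor:tensor}
Let $\pi_1,\pi_2$ be unramified representations of $H(F)$ of Arthur types $e_1,e_2$. The unramified spectrum of $\pi_1\otimes\pi_2$ has a single Arthur type $e'$, and $h_{e'}$ is the point of the dominant chamber nearest to $h_{e_1}+h_{e_2}-2\rho$.
\end{corollary}

For example, let $H=E_8$ and let $e_1=e_2$ be subregular, which is the type of the minimal representation. Then $h_{e_1}+h_{e_2}-2\rho$ has label $-2$ at the branch node and $2$ elsewhere. The nearest dominant point has label $0$ at the branch node, $1$ at its neighbours and $2$ elsewhere. So $e'$ is the orbit $E_7$.

Inducing the trivial representation gives a second consequence. Here $H$ need not be spherical.

\begin{corollary}\label{cor:L2}
The unramified spectrum of $L^2(G(F)/H(F))$ has a single Arthur type. It is given by Theorem \ref{thm:main}(2) with $b=2d_H-d_G$.
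\end{corollary}

Our hypothesis on $H\subset G$ holds for diagonals and for Levi subgroups over every $F$. For a fixed inclusion of split groups over a number field, it holds at all but finitely many places. We do not treat non-split groups, inclusions that do not extend over $O$, or the ramified members of Arthur packets.

\subsection{Reduction to the local Hecke stack}
Let $\beta=|\mu_0|$. An estimate of matrix coefficients shows that the real part of any parameter $t$ in the spectrum of $\Pi$ has length at most $\beta$. The difficulty is to produce a nilpotent element $x$ with $\Ad(t)x=q^{\pm1}x$ and $|h_x|\ge\beta$.

The $B(O)$-fixed vectors of $\Pi$ come from sheaves on the stack $L^+H\backslash\Gr_G$, on which the Satake categories of $A$ and $B$ both act. This stack has infinitely many points in general, and its sheaves are not generated by the unit object. We therefore use the main device of Fu's paper \cite{Fu}: put a Satake sheaf at a moving leg, keep the other sheaf at a leg fixed in the special fibre, and take nearby cycles. At the moving leg only the unit object is involved. So an identity between Hecke operators applied to the unit holds for every sheaf.

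We apply this to an identity of the form
\[
\theta=\xi\circ\varepsilon^a\circ\xi^\dagger .
\]
Here $\xi$ and $\xi^\dagger$ are restriction and Gysin maps between Schubert varieties of $G$ and $H$, and $\varepsilon$ is the Lefschetz operator for $B$. Under the derived Satake equivalence, $\theta$ is a matrix of functions on $\operatorname{Lie}\widehat A$ and $\varepsilon$ is a matrix of functions on $\operatorname{Lie}\widehat B$. If $\theta(e)\ne0$, then everything lying over $e$ is supported where $\varepsilon^a\ne0$. This produces $x$.

\subsection{Computation on the projective line}
It remains to show that $\theta(e)\neq0$. This statement does not involve $F$, so we may prove it in equal characteristic. We let $\theta$ act on intersection complexes on the stack of $A$-bundles on $\mathbb P^1$ with two parabolic points. Those in the two-sided cell attached to $e$ have perverse amplitude $\langle h_e,\nu\rangle$ under the Hecke operator $T_\nu$. Because $\mu_0$ is a maximizer, $\xi$ and $\xi^\dagger$ are isomorphisms onto the relevant summands in the two extreme perverse degrees. Hard Lefschetz then shows that $\theta$ does not vanish on the cell.

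\subsection{Organization of the paper}
In Section \ref{s:basic} we recall the Satake categories, define $\theta$, and state the two theorems on which the proof rests. In Section \ref{s:central} we construct the central functors and deduce the existence of $x$. In Section \ref{s:P1} we prove that $\theta(e)\ne0$. In Section \ref{s:spec} we bound the spectrum and finish the proof.

\subsection{Related work}
Clozel \cite{Clo} derived the statement from Arthur's global conjectures. Venkatesh \cite{Ven} proved it for $GL_n$ in the case of Levi subgroups and tensor products, with explicit formulas; see also Lapid--Rogawski \cite{LR}. We know of no earlier unconditional proof for general groups. Our argument uses no case of the Ramanujan conjecture and no classification of the unitary dual.

The central functor is due to Gaitsgory \cite{Gai}. It was carried to mixed characteristic in \cite{ALWY}, using \cite{AGLR}, and Fu \cite{Fu} uses a twisted version to compute depth-zero parameters. We do not need the two assumptions made in \cite{Fu}. The passage between characteristics is due to Bando \cite{Ban} and Fargues--Scholze \cite{FS}.

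The idea that a period defines a correspondence between dual Lie algebras, which should govern the transfer of Arthur parameters, is due to Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}. The maps $\xi$ are of the kind that Liu and Wang \cite{LW} call special cohomological correspondences. The link between the Arthur $SL_2$ and the Lefschetz operator goes back to Arthur. The function $2d_H-d_G$ appears in the temperedness criterion of Benoist--Kobayashi \cite{BK}, and the choice of $\mu_0$ is modelled on Kempf \cite{Kem}. The relation between cells and nilpotent orbits is due to Lusztig \cite{Lus}, and its relation with central sheaves to Bezrukavnikov \cite{Bez}.

\subsection{Notation}
\begin{itemize}
\item $k=\overline{\mathbb F}_q$. We fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. All sheaves have these coefficients.
\item $K_A=A(O)$, and $\cH_A$ is the spherical Hecke algebra. We write $\widehat\varphi$ for the Satake transform of $\varphi\in\cH_A$, and $\chi_V\in\cH_A$ for the element with $\widehat\chi_V(s)=\tr(s|V)$. The same notation is used for $B$.
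\item $V_\nu$ is the irreducible representation with highest weight $\nu$.
\item $\fa$ and $\fb$ are the Lie algebras of $\widehat A$ and $\widehat B$. We identify them with their duals.
\item $\beta=\max(0,\sup_{\mu\neq0}b(\mu)/|\mu|)$. If $\mu_0$ is as in Theorem \ref{thm:main}, then $|\mu_0|=\beta$ and $b(\mu_0)=\beta^2$. The vector $\mu_0$ is rational, since $b$ is rational and piecewise linear.
\end{itemize}
The set of parameters of a given Arthur type is stable under inversion, and $b(-\mu)=b(\mu)$. So conventions that exchange $V$ and $V^*$ do not matter.

\section{Basic notions}\label{s:basic}

\subsection{Unramified vectors}\label{ss:vectors}
Fix $\pi$ of Arthur type $e$, with Satake parameter $s$ and unit spherical vector $v$. For $f\in C_c(K_B\backslash G(F)/K_A)$, put
\[
v_f(g)=\int_{A(F)}f(gy)\,\pi(y)v\,dy\qquad(g\in G(F)).
\]
Since $v$ generates $\pi$, the $v_f$ form a dense subspace of $\Pi^{K_B}$. We have $\Pi(\varphi)v_f=v_{\varphi*f}$ for $\varphi\in\cH_B$. Define $f_g\in\cH_A$ by $f_g(y)=\int_{K_A}f(gk y)\,dk$. Then $\langle v_f(g),v\rangle=\widehat{f_g}(s)$, and so
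\begin{equation}\label{eq:vanish}
v_f=0\iff \widehat{f_g}(s)=0\text{ for all }g\in G(F).
\end{equation}
An unramified representation is weakly contained in $\Pi$ exactly when its parameter lies in the joint spectrum of $\cH_B$ on $\Pi^{K_B}$. This spectrum is the closure of the union of the supports of the spectral measures of the $v_f$.

\subsection{Local Hecke stacks}
For $\Gamma=G$ or $H$, let $\Hk_\Gamma=L^+\Gamma\backslash\Gr_\Gamma$. It has an \emph{equal characteristic} version, defined with $k[[t]]$, and an \emph{arithmetic} version, defined with the ramified Witt vectors of $F$ \cite{Zhu}. We consider constructible complexes with bounded support.

\begin{theorem}[{\cite{Ban}, \cite[\S VI.6]{FS}}]\label{thm:compare}
Let $C$ be a completed algebraic closure of $F$. Consider the following two families of local Hecke stacks, both functorial in $\Gamma$:
\begin{enumerate}
\item Bando's family over the perfect affine line, which joins the two versions of $\Hk_\Gamma$ when $F$ has characteristic zero;
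\item the family over $\Spd O_C$, whose special fibre is the arithmetic version.
\end{enumerate}
In each family, a complex is universally locally acyclic (ULA) if and only if it is locally constant, with perfect stalks, along every Schubert stratum. Restriction of ULA complexes to a geometric fibre is a monoidal equivalence.
\end{theorem}

If $F$ has positive characteristic, the two versions differ only by perfection and (1) is not needed.

\begin{theorem}[{\cite{BF}, \cite{Zhu}, \cite{Ban}}]\label{thm:satake}
In both versions there is a monoidal functor $V\mapsto\cS_V$ from representations of $\widehat\Gamma$ to perverse sheaves on $\Hk_\Gamma$, sending $V_\nu$ to the intersection complex $\cS_\nu$. There are isomorphisms
\[
\Hom^*(\cS_V,\cS_{V'})=\big(\C[\operatorname{Lie}\widehat\Gamma]\otimes\Hom(V,V')\big)^{\widehat\Gamma},
\]
compatible with composition, convolution and Theorem \ref{thm:compare}. Linear functions have degree $2$.
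\end{theorem}

We thus regard morphisms between Satake sheaves as equivariant matrix-valued polynomials. We normalize the Weil structures so that $\cS_V$ has trace function $\chi_V$. Geometric Frobenius then acts on polynomials of degree $j$ by $q^j$. Indeed, these morphisms embed into maps between equivariant cohomology groups, on which Frobenius acts by the corresponding scalars.

In equal characteristic, let $\varepsilon_\nu\in\Hom^2(\cS_\nu,\cS_\nu)$ be the Chern class of an ample determinant line bundle. As a polynomial it is linear. For nilpotent $x$, equivariance shows that $\varepsilon_\nu(x)$ raises weights by $2$ for an $SL_2$ attached to $x$. Hence
\begin{equation}\label{eq:eps}
\varepsilon_\nu(x)^n\ne0\ \Longrightarrow\ n\le\langle h_x,\nu\rangle .
\end{equation}

\subsection{The morphism $\theta$}\label{ss:theta}
Let $\cC$ be the category of complexes on $L^+B\backslash LG/L^+A$, in either version. It is the $L^+H$-equivariant derived category of $\Gr_G$; in case (I) we use inversion to see this. Left and right convolution give commuting functors $T^B_V$ and $T^A_W$ on $\cC$. Let $\one$ be the sheaf at the base point. Since $G/H$ is affine, the map $\iota:\Gr_H\to\Gr_G$ is a closed immersion. The objects $T^B_V\one$ and $T^A_W\one$ are the Satake sheaves of $G$ and the direct images of those of $H$.

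We work for now in equal characteristic. For dominant $\mu\in\Lambda_H$, the Schubert cell $\Gr_H^\mu$ is a smooth closed subvariety of codimension $\kappa(\mu)$ in $\Gr_G^\mu$. The restriction map on these cells extends to a morphism
\[
\cS^G_\mu\to\iota_*\cS^H_\mu[\kappa(\mu)].
\]
To see this, note that the stalks of $\iota^*\cS^G_\mu$ have parity $d_G(\mu)$, the costalks of $\cS^H_\mu$ have parity $d_H(\mu)$, and the strata have even equivariant cohomology. So the obstruction to extending lies in a group that vanishes. The Verdier dual of this morphism extends the Gysin map. In both cases (R) and (I) we obtain a pair of mutually dual morphisms
\[
\xi_\mu:T^B_{\mu^B}\one\to T^A_{\mu^A}\one[\kappa(\mu)],\qquad
\xi_\mu^\dagger:T^A_{\mu^A}\one[-\kappa(\mu)]\to T^B_{\mu^B}\one .
\]

From here until Section \ref{s:spec} we assume that $\beta>0$. Choose a positive integer $m_0$ with $m_0\mu_0\in\Lambda_H$, and put
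\[
\lambda=m_0\mu_0^B,\qquad a=b(m_0\mu_0)=\beta|\lambda|,\qquad
\Omega=\{\mu\in\Lambda_H\text{ dominant}:\ \mu^B=\lambda,\ b(\mu)=a\}.
\]
The set $\Omega$ is finite and nonempty, and $a$ is a positive integer. Let $W=\bigoplus_{\mu\in\Omega}V_{\mu^A}$. Let $\xi$ and $\xi^\dagger$ have components $\xi_\mu$ and $\xi^\dagger_\mu$ for $\mu\in\Omega$. Define
\[
\theta=\xi\circ\varepsilon_\lambda^a\circ\xi^\dagger\in\End^*_{\cC}(T^A_W\one).
\]
In case (I) this endomorphism ring is $\End^*(\cS_W)$. In case (R), by parity, it is $\End^*(\cS_W)\otimes_{H^*_G(\mathrm{pt})}H^*_H(\mathrm{pt})$. In both cases we can write
\begin{equation}\label{eq:theta}
\theta=\theta_0+\sum_i\eta_i\theta_i,\qquad \theta_i\in(\C[\fa]\otimes\End W)^{\widehat A},\quad \eta_i\in H^{>0}_H(\mathrm{pt}),
\end{equation}
where the sum is empty in case (I).

\subsection{Statements of the main steps}

\begin{theorem}\label{thm:nonvanishing}
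We have $\theta_0(e)\ne0$.
\end{theorem}

\begin{theorem}\label{thm:support}
Let $t\in\widehat B$ be semisimple. Suppose that $\widehat\varphi(t)=0$ for every $\varphi\in\cH_B$ that annihilates $\Pi^{K_B}$. Then there is $x\in\fb$ with $\Ad(t)x=q^{\pm1}x$ and $\varepsilon_\lambda(x)^a\ne0$.
\end{theorem}

We deduce Theorem \ref{thm:support} from Theorem \ref{thm:nonvanishing} in Section \ref{s:central}. The proof of Theorem \ref{thm:nonvanishing}, in Section \ref{s:P1}, is independent of Section \ref{s:central}.

\section{Central functors and the annihilator}\label{s:central}

In this section $\cC$ denotes the arithmetic version.

\subsection{Nearby cycles with two legs}

\begin{proposition}\label{prop:central}
There are graded natural transformations $\xi:T^B_\lambda\to T^A_W$ and $\xi^\dagger:T^A_W\to T^B_\lambda$ of endofunctors of $\cC$ such that
\[
\xi\circ\varepsilon_\lambda^a\circ\xi^\dagger=\theta_0+\sum_i\eta_i\theta_i .
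\]
Here $\varepsilon_\lambda$ and the $\theta_i$ act by convolution, and the $\eta_i$ act through equivariant cohomology.
\end{proposition}

\begin{proof}
Let $\cK$ be the graded full subcategory of complexes on $L^+H\backslash\Gr_G$ whose objects are the $\cS^G_U$ and the $\iota_*\cS^H_{U'}$. It makes sense over each family in Theorem \ref{thm:compare} and over each fibre.

Every $\Hom$ space in $\cK$ is a $\Hom$ space on $\Hk_H$ between complexes of the form $\cS^H_{U'}$, $\iota^*\cS^G_U$ or $\iota^!\cS^G_U$. This is clear unless both objects come from $G$. In that case use
\[
\Hom^*(\cS^G_{U_1},\cS^G_{U_2})=\Hom^*(\one,\iota^!\cS^G_{U_2\otimes U_1^*}).
\]
These complexes are ULA, by the criterion in Theorem \ref{thm:compare} and Verdier duality. So restriction to a fibre is an equivalence on $\cK$. We may therefore transport $\xi$, $\xi^\dagger$ and the identity \eqref{eq:theta} to the family over $\Spd O_C$.

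Now consider the Beilinson--Drinfeld Grassmannian of $G$ with one leg in $\Spd O_C$ and a second leg fixed at the closed point, as in \cite[\S4]{ALWY} and \cite[\S4.7]{Fu}. Let $\mathcal Y$ be its quotient by the two-leg positive loop group of $H$. The special fibre of $\mathcal Y$ is the stack underlying $\cC$. Its generic fibre is the product of that stack with $L^+H\backslash\Gr_{G,C}$. Let $i$ and $j$ be the inclusions of the two fibres. For $K\in\cK$ and $P\in\cC$, put
\[
\Psi(K,P)=i^*Rj_*(K_C\boxtimes P).
\]
This is a functor of both variables.

Suppose $K=\cS^G_U$. Form the twisted product of $P$ at the fixed leg, followed by $\cS^G_U$ at the moving leg, and push it forward to $\mathcal Y$. Suppose instead $K=\iota_*\cS^H_{U'}$. Form the twisted product of $\cS^H_{U'}$ at the moving leg, followed by $P$ at the fixed leg, and push it forward to $\mathcal Y$. In both cases the pushforward is proper on the support, so the result $\mathcal E$ is ULA over $\Spd O_C$. Its generic fibre is $K_C\boxtimes P$, and its special fibre is the corresponding convolution.

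A ULA complex satisfies $\mathcal E\cong Rj_*j^*\mathcal E$ \cite[\S6]{AGLR}. On bounded parts the loop group acts through a smooth jet quotient, so this applies on the stack $\mathcal Y$. Hence $\Psi(T^B_V\one,P)=T^B_VP$ and $\Psi(T^A_W\one,P)=T^A_WP$.

The complexes $\mathcal E$ are functorial for morphisms on $\Hk_G$ and on $\Hk_H$ respectively. The classes $\eta_i$ at the moving leg extend to $\mathcal Y$. So $\Psi$ carries all of these to their usual actions. Applying $\Psi$ to \eqref{eq:theta} proves the proposition.
\end{proof}

\subsection{Traces at a nilpotent element}
Let $K$ be a complex on the arithmetic $\Hk_A$. By Theorem \ref{thm:satake}, there is a graded $\widehat A$-equivariant $\C[\fa]$-module $N(K)$ with
\[
\Hom_{\widehat A}(U,N(K))=\Hom^*(K*\cS_U,\one).
\]
We have $N(\cS_U)=\C[\fa]\otimes U^*$. Triangles give long exact sequences, so $N(K)$ is always finitely generated.

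If $K$ has a Weil structure, let $\gamma$ act on $N(K)$ as the product of $s^{-1}$ and inverse Frobenius. This action is semilinear. It covers the automorphism $x\mapsto q^{\pm1}\Ad(s)x$ of $\fa$, or its inverse. Since $s$ is of Arthur type $e$, one of the two nilpotent members of its $\mathfrak{sl}_2$-triple is fixed by this automorphism. Both lie in the orbit of $e$, and we call the fixed one $e$. Write $\C_e$ for its residue field.

\begin{lemma}\label{lem:trace}
Let $f_K\in\cH_A$ be the trace function of $K$. Then
\[
\widehat{f_K}(s)=\sum_{i,n}(-1)^{i+n}\tr\big(\gamma\,\big|\operatorname{Tor}_i^{\C[\fa]}(N(K)^{(n)},\C_e)\big),
\]
where $N(K)^{(n)}$, for $n=0,1$, is the part of degree congruent to $n$ modulo $2$.
\end{lemma}

\begin{proof}
Both sides are additive in triangles. So we may assume that $K$ is $\cS_U$ tensored with a line on which Frobenius acts by a scalar $c$. Then both sides equal $c\tr(s|U)$.
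\end{proof}

\subsection{Proof of Theorem \ref{thm:support}}
Let $P\in\cC$ have a Weil structure, with trace function $f$. Such functions span $C_c(K_B\backslash G(F)/K_A)$: take for $P$ the $!$-direct images from rational points. Fix $g\in G(F)$.

By Theorem \ref{thm:satake} there is a graded $\widehat A\times\widehat B$-equivariant module $N$ over $R=\C[\fa]\otimes\C[\fb]$ such that
\[
\Hom_{\widehat A\times\widehat B}(U\boxtimes V,N)=H^*\big((T^B_VT^A_UP)_g\big)^* .
\]
Put $N_V=\Hom_{\widehat B}(V,N)$. Pull $T^B_VP$ back to $\Gr_A$ along $y\mapsto gy$. Then apply $!$-averaging over $L^+A$, normalized to be left adjoint to the forgetful functor. Call the result $K_V$. Averaging commutes with right convolution, so $N_V=N(K_V)$. The trace function of $K_V$ is $(\chi_V*f)_g$, up to a nonzero constant independent of $V$. Lemma \ref{lem:trace} therefore computes $\widehat{(\chi_V*f)_g}(s)$ from $N_V\otimes^L_{\C[\fa]}\C_e$.

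Let $I\subset\C[\fb]$ be the ideal generated by the matrix entries of $\varepsilon_\lambda^a$.

\begin{lemma}\label{lem:acyclic}
If $\cF$ is a $\C[\fb]$-module killed by $I$, then $N\otimes^L_R(\C_e\otimes\cF)=0$.
\end{lemma}

\begin{proof}
Evaluate the transformations of Proposition \ref{prop:central} on the objects $T^B_VT^A_UP$. By naturality they commute with all morphisms in the variables $U$ and $V$. So they define $R$-linear maps, in both directions, between $N\otimes W^*$ and $N\otimes V_\lambda^*$. The classes $\eta_i$ have positive degree, so they act by zero on stalks.

Taking matrix entries, we find that each entry of $\theta_0$ acts on $N$ as a sum of operators $u\circ r\circ u'$, with $r\in I$ and $u,u'\in\End_R(N)$. Such operators act by zero on $\operatorname{Tor}^R_*(N,\C_e\otimes\cF)$. By Theorem \ref{thm:nonvanishing}, some entry of $\theta_0$ acts there by a nonzero scalar. So these Tor groups vanish.
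\end{proof}

Let $\cF$ be a finitely generated graded $\widehat B$-equivariant $\C[\fb]/I$-module. Choose a finite equivariant free resolution over $\C[\fb]$. Let its $m$-th term be generated by representations $V_{m,n}$ in polynomial degrees $n$. Put
\[
\varphi_\cF=\sum_{m,n}(-1)^mq^{-n}\chi_{V_{m,n}^*}\in\cH_B .
\]
Tensor the resolution with $N$ and take $\widehat B$-invariants. This gives a finite complex of finitely generated $\C[\fa]$-modules with terms $N_{V_{m,n}^*}$. Its differentials commute with $\gamma$ once $\gamma$ is multiplied by $q^{-n}$ on each term. By Lemma \ref{lem:acyclic}, it becomes acyclic after applying $\otimes^L\C_e$. By Lemma \ref{lem:trace},
\[
\widehat{(\varphi_\cF*f)_g}(s)=0 .
\]
This holds for all $f$ and $g$. By \eqref{eq:vanish}, $\varphi_\cF$ annihilates $\Pi^{K_B}$. So $\widehat{\varphi_\cF}(t)=0$ for all $\cF$.

Let $Z\subset\fb$ be the zero locus of $I$. The number $\widehat{\varphi_\cF}(t)$ is the value of the class $[\cF]\in K_0^{\widehat B\times\mathbb G_m}(\fb)$ at a semisimple element $\tau=(t^{\pm1},q^{\pm1})$. Thomason's localization theorem \cite{Tho} says that the equivariant $K$-theory of a variety with no $\tau$-fixed point vanishes after localization at $\tau$. Suppose that $\tau$ had no fixed point in $\fb\smallsetminus Z$. The localization sequence would then give an $\cF$ on $Z$ whose class is nonzero at $\tau$. This is a contradiction. So $\tau$ fixes some $x\notin Z$, which proves Theorem \ref{thm:support}. \qed

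\section{Nonvanishing of $\theta$}\label{s:P1}

In this section everything is in equal characteristic, over $k$. We use the decomposition theorem and relative hard Lefschetz for projective morphisms \cite{BBD}, \cite{Sun}. Our stacks are not quasi-compact, so direct sums are understood to be locally finite.

\subsection{Two-sided cells}
Let $\cB$ be the stack of $A$-bundles on $\mathbb P^1$ with Borel reductions at $0$ and $\infty$. Its points are indexed by the extended affine Weyl group of $A$. The point $w$ has codimension $l(w)$. Let $Q_w$ be the intersection complex of its closure. We write $T^A_\nu$ also for the Hecke functor on $\cB$ at the point $1\in\mathbb P^1$.

\begin{proposition}\label{prop:cell}
There are disjoint sets $\fc\neq\emptyset$ and $\fs$ of sheaves $Q_w$ with the following properties, for every dominant $\nu$.
\begin{enumerate}
\item If $Q\in\fs$, the simple summands of $T^A_\nu Q$ are shifts of members of $\fs$. If $Q\in\fc$, they are shifts of members of $\fc\cup\fs$.
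\item If $Q\in\fc$, the largest $n$ such that $\pH^n(T^A_\nu Q)$ has a summand in $\fc$ is $\langle h_e,\nu\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first express the multiplicities in the affine Hecke algebra $\mathbb H$. Let $T_w$ and $C'_w$ be its standard and Kazhdan--Lusztig bases, and put $\mathsf v=q^{1/2}$. Let $z_\nu$ be the Bernstein central element attached to $V_\nu$.

Let $\mathbb H$ act on functions on $\cB(\mathbb F_q)$ by modifications at $0$, twisted by the involution $T_w\mapsto(-q)^{l(w)}T_{w^{-1}}^{-1}$. Acting on the indicator function $1_1$ identifies $\mathbb H$ with the finitely supported functions, and sends $T_w$ to $(-q)^{l(w)}1_w$. The spherical Hecke operator at $1$ commutes with the modifications at $0$ and $\infty$. So it acts by a central element. Evaluation on Eisenstein series shows that this element is $z_\nu$, up to sign and duality; see \cite{Pra}.

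The automorphism group of the point $w$ has $c\,q^{l(w)}$ rational points, with $c$ constant. The stalks of $Q_w$ are given by the inverse Kazhdan--Lusztig polynomials \cite{KL}, \cite{KT}. Pair functions by summing over $\cB(\mathbb F_q)$ with weights $1/|\mathrm{Aut}|$. The inversion formula then says that the trace functions of the $Q_w$ form the basis dual to the $C'_w$, up to signs and a common factor.

All this holds over every finite extension of $\mathbb F_q$, and $T^A_\nu Q_w$ is pure. Hence the multiplicity of $Q_y$ in $\pH^n(T^A_\nu Q_w)$ is the absolute value of the coefficient of $\mathsf v^nC'_w$ in $z_\nu C'_y$, up to replacing $V_\nu$ by its dual. That replacement does not change $\langle h_e,\nu\rangle$.

The remaining statements depend only on the simple factors of the adjoint group, to which we apply \cite{Lus}. Let $\mathbf c$ be the two-sided cell attached to $e$. Let $\fc$ consist of the $Q_w$ with $w\in\mathbf c$. Let $\fs$ consist of the $Q_w$ with $w$ strictly above $\mathbf c$, in the order for which the identity is maximal. Then (1) holds.

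For (2), let $J$ be Lusztig's asymptotic ring of $\mathbf c$, with basis $t_w$. On the cell module, $z_\nu$ acts as multiplication by a central element $\sum_n\zeta_n\mathsf v^n$ of $J[\mathsf v^{\pm1}]$. Let $V_{\nu,n}$ be the $h_e$-weight space of weight $n$ in $V_\nu$. By the classification of simple $J_\C$-modules in part IV of \cite{Lus}, the eigenvalues of $\zeta_n$ on these modules are the numbers $\pm\tr(z|V_{\nu,n})$. Here $z$ runs over the semisimple elements centralizing the $SL_2$ of $e$.

The ring $J_\C$ is finite over its finitely generated centre. It has a positive definite trace form for the anti-involution $t_w^\flat=t_{w^{-1}}$. So a central element with only zero eigenvalues is zero. Hence $\zeta_n\ne0$ if and only if $V_{\nu,n}\ne0$.

The coefficients of $\zeta_n$ all have the same sign, because $z_\nu C'_w$ is, up to sign, the class of a mixed perverse sheaf \cite{Gai}. The structure constants of $J$ are nonnegative, and every $t_x$ occurs in some product $t_yt_wt_{y'}$. So if $\zeta_nt_w=0$ for one $w\in\mathbf c$, then $\zeta_n=0$. Finally, the transpose of multiplication by $\zeta_n$ is multiplication by $\zeta_n^\flat$, to which the same argument applies. This proves (2).
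\end{proof}

\subsection{A stack on which $B$ acts}
We define a stack $\cX$ and a functor $u:D(\cB)\to D(\cX)$.

In case (I), let $\cX$ classify a $G$-bundle on $\mathbb P^1$, a reduction to $H$ away from $1$, and Borel reductions of the resulting $H$-bundle at $0$ and $\infty$. Since $G/H$ is affine, $\cX$ is ind-algebraic and $\cB$ is a closed substack. Let $u$ be the direct image.

In case (R), let $\cX$ classify a point of $\cB$ with a reduction to $H$ on the formal disc at $1$. It is the limit of the stacks $\cX_n$ defined using $n$-jets. These are smooth over $\cB$ with connected fibres, and the transition maps are affine space bundles. Let $D(\cX)$ be the union of the $D(\cX_n)$ under shifted pullback. Let $u$ be shifted pullback. Each argument below takes place on a single $\cX_n$ with $n$ large.

In both cases the following facts hold.
\begin{enumerate}
\item[(a)] The functor $u$ is perverse exact and commutes with Verdier duality. It is fully faithful on perverse sheaves, with image closed under subquotients \cite[4.2.5--4.2.6]{BBD}. It has a right exact left adjoint $u^L$.
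\item[(b)] Modifications at $1$ give an action $T^B_V$ of the Satake category of $B$ on $D(\cX)$. If $P$ is pure perverse, then $T^B_VP$ is the direct image of a pure perverse sheaf under a projective map, and $\varepsilon_V$ is a relatively ample class.
\item[(c)] Convolution at $1$ lets objects of $\cC$ act as functors $D(\cB)\to D(\cX)$, compatibly with duality. The objects $T^B_V\one$ and $T^A_U\one$ act as $T^B_Vu$ and $uT^A_U$.
\end{enumerate}
By base change,
\[
u^LT^B_VuQ=\Phi(\cS_V)*Q,
\]
where $\Phi(\cS_V)$ is a complex on $\Hk_A$. In case (I), $\Phi=\iota^*$. In case (R), $\Phi$ is $\iota_*$ followed by the left adjoint of the forgetful functor from $L^+G$-equivariant to $L^+H$-equivariant complexes.

Call a complex on $\cB$ \emph{negligible} if its perverse constituents lie in $\fs$. Call a complex on $\cX$ negligible if its perverse constituents are shifts of summands of objects $T^B_VuQ$ with $Q\in\fs$. By Proposition \ref{prop:cell}(1) and the formula above, the functors $u$, $u^L$ and $T^B_V$ preserve negligible objects. For $Q\in\fc$ we have $\pH^0(u^LuQ)=Q$, so $uQ$ is not negligible.

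The \emph{$\fc$-part} of a semisimple perverse sheaf is the sum of its summands in $\fc$, or in $u(\fc)$.

\subsection{The extreme perverse degrees}
Fix $Q\in\fc$.

\begin{lemma}\label{lem:Phi}
\begin{enumerate}
\item The sheaf $\pH^n(\Phi(\cS_{V_\lambda^*\otimes V_\lambda})*Q)$ is negligible for $n>2a$.
\item The map $\Phi(\cS_\lambda)*Q\to\bigoplus_{\mu\in\Omega}T^A_{\mu^A}Q[\kappa(\mu)]$ adjoint to $\xi$ induces an isomorphism on $\pH^a$, modulo negligible objects.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_m$ be the category of complexes on $\Hk_A$ generated under extensions by the $\cS_\nu[-i]$ with $i+\langle h_e,\nu\rangle\le m$. If $K\in D_m$, then $\pH^n(K*Q)$ is negligible for $n>m$, by Proposition \ref{prop:cell}.

The $!$-extension from the stratum $\nu$ of a complex in perverse degrees $\le i$ lies in $D_{i+\langle h_e,\nu\rangle}$. By parity of stalks, the fibre of the map to $\cS_\nu$ from the $!$-extension of the constant perverse sheaf lies in $D_{\langle h_e,\nu\rangle-1}$.

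The Schubert stratification of $\Gr_H$ filters $\Phi(\cS_V)$. The graded pieces $\Phi_\mu$ are indexed by the dominant $\mu\in\Lambda_H$ such that $\mu^B$ is at most some highest weight of $V$. We claim that $\Phi_\mu$ is the $!$-extension, from the stratum $\mu^A$, of a complex in perverse degrees $\le-\kappa(\mu)$. We also claim that if $V=V_{\mu^B}$, its cohomology in degree $-\kappa(\mu)$ has rank one.

In case (I) this is because $\cS_V$ has stalks in degrees $\le-d_G(\mu)$ along $\Gr^\mu_H$. In case (R), let $\Delta^H_\mu$ and $\nabla^G_\nu$ be the $!$- and $*$-extensions of constant perverse sheaves on strata. Adjunction gives
\[
\Hom^j(\Phi\Delta^H_\mu,\nabla^G_\nu)=
\begin{cases}H^{j-\kappa(\mu)}_{L^+H}(\Gr_H^\mu)&\text{if }\nu=\mu^A,\\ 0&\text{otherwise},\end{cases}
\]
and the claims follow. Thus $\Phi_\mu\in D_{b(\mu)}$ in both cases.

Recall that $\nu\le\nu'$ for dominant coweights implies $|\nu|\le|\nu'|$, with equality only if $\nu=\nu'$. For $V=V_\lambda^*\otimes V_\lambda$ we get $b(\mu)\le\beta|\mu|\le2\beta|\lambda|=2a$. This proves (1).

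For $V=V_\lambda$ we get $b(\mu)\le a-1$ unless $\mu\in\Omega$. The members of $\Omega$ have maximal norm, so their strata are open in the support. We obtain maps
\[
\bigoplus_{\mu\in\Omega}\Phi_\mu\longrightarrow\Phi(\cS_\lambda)\longrightarrow\bigoplus_{\mu\in\Omega}\cS_{\mu^A}[\kappa(\mu)].
\]
The first has cone in $D_{a-1}$. The composite is diagonal, since no stratum in $\Omega$ lies in the closure of another. By the construction of $\xi_\mu$, each diagonal entry is nonzero on the top cohomology of $\Phi_\mu$. So the composite has fibre in $D_{a-1}$.

Convolve with $Q$, take $\pH^a$, and work modulo negligible objects. The first map becomes surjective and the composite becomes bijective. This proves (2).
\end{proof}

\begin{lemma}\label{lem:amplitude}
Let $K=T^B_\lambda uQ$. Then $\pH^n(K)$ is negligible for $|n|>a$.
\end{lemma}

\begin{proof}
Suppose not. By the decomposition theorem and hard Lefschetz, there are $n>a$ and a simple non-negligible perverse sheaf $L$ such that $L[n]$ and $L[-n]$ are both summands of $K$. So the identity of $L[-n]$ factors through a morphism $\psi:K\to K[-2n]$.

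By adjunction, $\psi$ corresponds to a morphism
\[
\Phi(\cS_{V_\lambda^*\otimes V_\lambda})*Q\to Q[-2n].
\]
This factors through the truncation $Z$ of its source in perverse degrees $\ge2n$. By Lemma \ref{lem:Phi}(1), $Z$ is negligible. Then $\psi$ factors through the negligible object $T^B_\lambda uZ$. Hence $L$ is negligible, a contradiction.
\end{proof}

\begin{definition}
A graded morphism $\psi:\cS_U\to\cS_{U'}$ on $\Hk_A$ is \emph{effective} if, for every $Q\in\fc$, the map $T^A_UQ\to T^A_{U'}Q$ is nonzero on the $\fc$-part of perverse cohomology.
\end{definition}

Here a graded morphism is regarded as a morphism between sums of shifts.

\begin{proposition}\label{prop:effective}
The morphism $\theta_0$ is effective.
\end{proposition}

\begin{proof}
Keep $K=T^B_\lambda uQ$. By Lemma \ref{lem:amplitude} and right exactness, $\pH^a(u^LK)$ agrees with $\pH^0(u^L\,\pH^aK)$ modulo negligible objects. By (a), the functor $u\,\pH^0u^L$ projects a semisimple perverse sheaf onto its summands in the image of $u$. So Lemma \ref{lem:Phi}(2) says that $\xi$ induces an isomorphism between the $\fc$-parts of
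\[
\pH^a(K)\quad\text{and}\quad\bigoplus_{\mu\in\Omega}u\,\pH^{a+\kappa(\mu)}(T^A_{\mu^A}Q).
\]
We have $a+\kappa(\mu)=\langle h_e,\mu^A\rangle$ for $\mu\in\Omega$. So these $\fc$-parts are nonzero, by Proposition \ref{prop:cell}(2).

The members of $\fc$ are self-dual. By duality, $\xi^\dagger$ induces an isomorphism onto the $\fc$-part of $\pH^{-a}(K)$. By hard Lefschetz, $\varepsilon_\lambda^a$ is an isomorphism $\pH^{-a}(K)\to\pH^a(K)$, and it preserves $\fc$-parts. Hence $\theta$ is nonzero on $\fc$-parts.

Each $\eta_i$ is an endomorphism of the identity functor of positive degree. It therefore acts by zero on the perverse cohomology of a sum of shifted perverse sheaves. So $\theta$ and $\theta_0$ induce the same map on perverse cohomology.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonvanishing}}
First, a tensor product of effective morphisms $\psi$ and $\psi'$ is effective. Let $Q\in\fc$. Since $\psi'$ is effective, the identity of a shift of some $Q'\in\fc$ factors through $\psi'_Q$. Then a shift of $\psi_{Q'}$ factors through $(\psi\otimes\psi')_Q$. So the latter is nonzero on $\fc$-parts.

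Put $n_\nu=\langle h_e,\nu\rangle$. Let $\tau_\nu\in\Hom^2(\cS_\nu,\cS_\nu)$ be the polynomial that sends $x\in\fa$ to its action on $V_\nu$. Let $\mathfrak J\subset\C[\fa]$ be the ideal generated by the entries of all the $\tau_\nu^{n_\nu+1}$.

No morphism with entries in $\mathfrak J$ is effective. Indeed, since $\widehat A$ is reductive, such a morphism is a sum of morphisms that factor through some $\tau_\nu^{n_\nu+1}\otimes\mathrm{id}_U$. The complex $T^A_UQ$ is a sum of shifts of members $Q'$ of $\fc\cup\fs$. By Proposition \ref{prop:cell} and hard Lefschetz, the $\fc$-part of $T^A_\nu Q'$ lies in degrees $[-n_\nu,n_\nu]$. So a natural map of degree $2n_\nu+2$ is zero on it.

A point $x$ in the zero locus of $\mathfrak J$ is nilpotent, and $\langle h_x,\nu\rangle\le n_\nu$ for all dominant $\nu$. Fix a regular dominant $\nu$. If equality holds for this $\nu$, then $h_x=h_e$, so $x$ is conjugate to $e$. Otherwise $\varepsilon_\nu(x)^{n_\nu}=0$ by \eqref{eq:eps}.

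Now suppose that $\theta_0(e)=0$. Then $\psi=\theta_0\otimes\varepsilon_\nu^{n_\nu}$ vanishes on the zero locus of $\mathfrak J$. By the Nullstellensatz, some tensor power of $\psi$ has entries in $\mathfrak J$. But $\theta_0$ is effective by Proposition \ref{prop:effective}, and $\varepsilon_\nu^{n_\nu}$ is effective by Proposition \ref{prop:cell}(2) and hard Lefschetz. So every tensor power of $\psi$ is effective. This contradiction proves the theorem. \qed

\section{The spectrum}\label{s:spec}

We now allow $\beta=0$.

\subsection{An upper bound}
For $t$ in the dual torus of $B$, write $|t|=q^{r(t)/2}$, where $r(t)$ is a real cocharacter.

\begin{proposition}\label{prop:bound}
If $t$ lies in the spectrum of $\cH_B$ on $\Pi^{K_B}$, then $|r(t)|\le\beta$.
\end{proposition}

\begin{proof}
Fix $f$ as in Subsection \ref{ss:vectors}, and let $\omega$ be the spherical function of $\pi$. For $\varphi\in\cH_B$, the number $\langle\Pi(\varphi)v_f,v_f\rangle$ is an integral over $H(F)$. In case (R) the integrand is $\varphi\cdot(f^**\omega*f)$, up to inversion of the variable. In case (I) it is $(f^**\varphi*f)\cdot\omega$. Convolution with $f$ changes Cartan types by a bounded amount.

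Below, $c$ and $m$ denote constants independent of $\nu$, $\mu$ and $\varphi$. On an element of Cartan type $\mu$ we have the standard bounds
\[
|\chi_{V_\nu}|\le\dim V_\nu\cdot q^{-d_B(\mu)/2},\qquad
|\omega|\le c\,(1+|\mu|)^m\,q^{(\langle h_e,\mu^A\rangle-d_A(\mu))/2}.
\]
The first follows from the Lusztig--Kato formula, and $\chi_{V_\nu}$ is supported where $|\mu|\le|\nu|$. The second follows from Harish-Chandra's integral formula and his estimate for $\Xi$. The double coset of $\mu$ in $H(F)$ has volume at most $c\,q^{d_H(\mu)}$. Since $d_A+d_B=d_G+d_H$, the product of the three powers of $q$ is $q^{b(\mu)/2}\le q^{\beta|\mu|/2}$.

Suppose that $\widehat\varphi$ involves only weights of norm at most $\varrho$. Let $\|\widehat\varphi\|_1$ be the sum of the absolute values of its coefficients. Expanding in irreducible characters, we obtain
\[
|\langle\Pi(\varphi)v_f,v_f\rangle|\le c\,(1+\varrho)^m\,q^{\beta \varrho/2}\,\|\widehat\varphi\|_1 .
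\]
Apply this to $(\varphi*\varphi^*)^n$, take $2n$-th roots, and let $n\to\infty$. We get
\[
|\widehat\varphi(t)|\le q^{\beta \varrho/2}\|\widehat\varphi\|_1
\]
on the support of the spectral measure of $v_f$, and hence on the whole spectrum.

Finally take $\widehat\varphi=\sum_we^{nw\nu}$, summed over the Weyl group of $B$, and let $n\to\infty$. This gives $\langle r(t),\nu\rangle\le\beta|\nu|$ for every $\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:end}
The spectrum is nonempty, since $\Pi^{K_B}\neq0$. Let $t$ be a point of it. If $\beta=0$, then $t$ is compact by Proposition \ref{prop:bound}. Also $\mu_0=0$, so the theorem holds with $e'=0$.

Suppose $\beta>0$. Every $\varphi$ that annihilates $\Pi^{K_B}$ vanishes at $t$. Theorem \ref{thm:support} therefore gives $x\in\fb$ with $\Ad(t)x=q^{\pm1}x$ and $\varepsilon_\lambda(x)^a\ne0$. The element $x$ is nilpotent. By the equivariant form of the Jacobson--Morozov theorem, $t$ is conjugate to $z\cdot h_x(q^{1/2})$, where $z$ is semisimple and centralizes an $SL_2$ attached to $x$.

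We have $r(t)=h_x+r(z)$. The two terms are orthogonal, since $h_x$ is a commutator in that $\mathfrak{sl}_2$ and $r(z)$ centralizes it. By \eqref{eq:eps} and Proposition \ref{prop:bound},
\[
\beta|\lambda|=a\le\langle h_x,\lambda\rangle\le|h_x|\,|\lambda|,
\qquad
|h_x|^2+|r(z)|^2\le\beta^2 .
\]
So all these inequalities are equalities. Hence $r(z)=0$, which means that $z$ is compact, and
\[
h_x=\frac{\beta}{|\lambda|}(\lambda,\,\cdot\,)=(\mu_0^B,\,\cdot\,).
\]
This determines the orbit $e'$ of $x$, independently of $t$ and $\pi$. The parameter $t$ is of Arthur type $e'$. \qed

\subsection{Tensor products and homogeneous spaces}
For Corollary \ref{cor:tensor}, apply case (R) to the diagonal $H\subset H\times H$. On the dominant chamber we have $b(\mu)=\langle h_{e_1}+h_{e_2}-2\rho,\mu\rangle$. Maximizing $b(\mu)-\frac12|\mu|^2$ on this chamber is the same as finding its point nearest to $h_{e_1}+h_{e_2}-2\rho$.

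For Corollary \ref{cor:L2}, apply case (I) to the trivial representation of $H(F)$. Its Arthur type is the regular orbit, so $\langle h_e,\mu^A\rangle=d_H(\mu)$ and $b=2d_H-d_G$. \qed

\end{document}
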